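\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\rad}{\mathsf r}
\newcommand{\vr}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}

\title{Nonradial rigidity and universality of Goldreich-Weber stars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study compactly supported weak solutions of the mass-critical Euler-Poisson system whose mass is at most slightly larger than the Chandrasekhar mass. They need not be symmetric, irrotational, or close to any given solution. We prove two results. First, an energy-conserving solution that contracts to a point in finite time is \emph{exactly} a homologous Goldreich-Weber star. Second, above the Chandrasekhar mass, a dispersing solution whose energy decreases to zero, or equals zero, converges after rescaling to the self-similarly expanding Goldreich-Weber star of the same mass. All other dispersing solutions with non-increasing energy expand at a linear rate.
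\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Euler-Poisson system}

An isolated Newtonian star with density $\rho\ge0$, velocity $u$ and pressure $\rho^{4/3}$ is described on $\R^3$ by
\begin{equation}\label{EP}
\begin{aligned}
\partial_t\rho+\dv(\rho u)&=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla\rho^{4/3}+\rho\nabla\phi_\rho&=0,
\qquad \phi_\rho=-|x|^{-1}*\rho .
\end{aligned}
\end{equation}
The mass, the moment of inertia, and the kinetic, internal and gravitational energies are
\[
M=\int\rho,\quad I=\int|x|^2\rho,\quad K=\frac12\int\rho|u|^2,\quad U=3\int\rho^{4/3},\quad W=\frac12\int\rho\,\phi_\rho .
\]
We write $V=U+W$ for the potential energy and $E=K+V$ for the total energy.

The \emph{dilation} $\rho\mapsto\lambda^{-3}\rho(\cdot/\lambda)$ preserves $M$ and divides both $U$ and $W$ by $\lambda$. This is why the system is called mass-critical. Its Lane-Emden steady states are dilates of one another, and their common mass is the Chandrasekhar mass $M_c$. The potential energy can be negative only when $M>M_c$.

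\subsection{Goldreich-Weber stars}

Goldreich and Weber \cite{GW} found solutions of \eqref{EP} that move by dilation:
\begin{equation}\label{GW}
\rho=\lambda^{-3}\bar\rho\Big(\frac{x-X}{\lambda}\Big),\qquad
u=\dot X+\frac{\dot\lambda}{\lambda}(x-X),\qquad \ddot X=0,\qquad \lambda^2\ddot\lambda=-a .
\end{equation}
Here $a$ is a constant and $\bar\rho$ is a radial, compactly supported solution of
\begin{equation}\label{profile}
\nabla\bar\rho^{4/3}+\bar\rho\nabla\phi_{\bar\rho}=a\bar\rho\,y .
\end{equation}
See also \cite{Makino,FuLin,HJ}; in the notation of \cite{HJ,HJL}, $a=-\delta$. We call \eqref{GW} a GW star. For $a=0$ the profile is a Lane-Emden density and $\lambda$ is affine in $t$. For $a>0$ a dilation reduces to $a=1$. Each mass $M$ slightly above $M_c$ carries exactly one profile with $a=1$, which we denote by $\rho_M$ (Proposition~\ref{unique}). The choice
\begin{equation}\label{lamstar}
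\lambda_*(t)=\big(3t/\sqrt2\,\big)^{2/3}
\end{equation}
gives the self-similarly expanding GW star, which has zero energy. Its time reversal collapses to a point.

\subsection{Main results and review}

The GW stars come from a very special ansatz. We ask whether they describe collapse and expansion in general. Near the Chandrasekhar mass the answer is as follows.

\begin{theorem}[Informal statement]\label{inf1}
For masses below $M_c+\eta$, with $\eta>0$ small, the only energy-conserving weak solutions that contract to a point are the GW stars.
\end{theorem}

\begin{theorem}[Informal statement]\label{inf2}
For masses in $(M_c,M_c+\eta)$, every dispersing weak solution with non-increasing energy either expands linearly or converges to the self-similarly expanding GW star. The second case occurs exactly when the limiting energy is zero.
\end{theorem}

The precise versions are Theorems~\ref{T1} and~\ref{T2}.

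The closest earlier results are perturbative. Had\v zi\'c and Jang \cite{HJ} proved radial stability of expanding GW stars. Had\v zi\'c, Jang and Lam \cite{HJL} removed the symmetry assumption. For the self-similar star they treat masses slightly above $M_c$ and small, smooth, irrotational perturbations of zero energy and momentum. Theorem~\ref{inf2} concerns the same regime of masses, and it allows large data, vorticity and shocks. Other expanding solutions were constructed by Cheng, Cheng and Lin \cite{CCL} and by Chen and Lin \cite{CL2}.

Work on collapse has mostly been constructive. We mention \cite{GHJ,GHJS} for softer pressure laws, and the radial complete collapse of white dwarfs with mass slightly above $M_c$ obtained by Chen and Lin \cite{CL1}. As noted in \cite{CL1}, infinitely many acoustic modes grow along the self-similar GW collapse. Theorem~\ref{inf1} shows that no nonlinear effect can restore complete collapse in this mass range while energy is conserved. The completely collapsing solutions form an explicit finite-dimensional family. We know of no earlier classification of this kind for \eqref{EP}.

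At $M=M_c$, Theorem~\ref{inf1} is the analogue of Merle's classification of minimal mass blow-up for the nonlinear Schr\"odinger equation \cite{Merle}, and the proof is short. The substance of the theorem is that exact rigidity persists above the critical mass. For the Schr\"odinger equation it does not, although the blow-up profile remains universal \cite{MR}.

Several of our tools are borrowed. The monotone quantities are the fluid versions of those used for the $N$-body problem by Sundman \cite{Sundman} and McGehee \cite{McGehee}, and the alternative in Theorem~\ref{inf2} parallels Chazy's hyperbolic and parabolic motions \cite{Chazy}. Compactness comes from Serre's compensated integrability \cite{Serre1,Serre2}, which is applied to self-gravitating gases in \cite{ST}. Our exclusion of density oscillations is a variant of the semicontinuity theorem of De Rosa, Serre and Tione \cite{DST}. Equation \eqref{profile} also governs self-similar blow-up for a critical Keller-Segel model \cite{BL}.

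Section~\ref{S:not} defines weak solutions and collects preliminary facts. Section~\ref{S:form} states the theorems and outlines the proof. Section~\ref{S:prof} treats the profiles, Section~\ref{S:conf} bounds the support, and Section~\ref{S:slow} studies solutions with small kinetic energy. The theorems are proved in Section~\ref{S:proof}. Appendix~\ref{App} contains two technical tools.

\section{Notation and preliminary lemmas}\label{S:not}

We write $B_r$ for the open ball of radius $r$ about the origin, $R=I^{1/2}$, and $\rad$ for the least $r$ such that $\rho$ is supported in $\overline{B_r}$. A density is \emph{centred} if $\int x\rho=0$. All masses are at most $2M_c$. Constants are absolute unless stated otherwise, and $\eta>0$ is decreased finitely many times.

\subsection{Weak solutions}

\begin{definition}\label{star}
A \emph{star} on an open time interval is a distributional solution $(\rho,u)$ of \eqref{EP}, with $\rho\ge0$ and $M>0$, such that on each compact subinterval $\rad$, $K$ and $U$ are essentially bounded and $\rho\nabla\phi_\rho$ is integrable in space-time. It is \emph{conservative} if $E$ is constant, and \emph{admissible} if $E$ is non-increasing.
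\end{definition}

Classical solutions with a physical vacuum boundary are conservative stars. We take $\rho$ and $\rho u$ weakly continuous in time; then $W$ is continuous. Statements about $K$, $U$ and $E$, including limits in time, are understood outside a null set of times.

By Lemma~\ref{Serre}, a star satisfies $\rho\in L^{5/3}_{\rm loc}$ in space-time. The Hardy-Littlewood-Sobolev and H\"older inequalities give
\begin{equation}\label{HLS2}
\iint\frac{\rho(x)\rho(z)}{|x-z|^2}\lesssim\|\rho\|_{3/2}^2\le\Big(\int\rho\Big)^{1/3}\int\rho^{5/3}.
\end{equation}
So for Lipschitz vector fields $b$ we may symmetrise:
\begin{equation}\label{sym}
\int\rho\,b\cdot\nabla\phi_\rho=\frac12\iint\frac{(b(x)-b(z))\cdot(x-z)}{|x-z|^3}\rho(x)\rho(z).
\end{equation}
Taking $b$ constant shows that the centre of mass moves uniformly. A Galilean transformation therefore makes any star centred for all times.

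Taking $b=x$ gives the virial identity $\frac12\ddot I=2K+V$. Define
\[
K_\sharp=\frac12\int\rho\Big|u-\frac{\dot R}{R}x\Big|^2=K-\frac12\dot R^2,\qquad
G=\Big(E-\frac12\dot R^2\Big)R=(K_\sharp+V)R .
\]
We call $G$ Sundman's function. The virial identity gives the first formula below, and the second follows from it when $E$ is monotone:
\begin{equation}\label{sundman}
R\ddot R=2K_\sharp+V,\qquad \mathrm dG=R\dd E-\dot RK_\sharp\dd t .
\end{equation}

Finally, differentiating $\int\chi^2\rho$ with $\chi=(1-\operatorname{dist}(\cdot,\mathcal A)/\delta)_+$ gives, for any Borel set $\mathcal A$,
\begin{equation}\label{transport}
\Big(\int_{\mathcal A}\rho(t)\Big)^{1/2}\le\Big(\int_{\mathcal A+B_\delta}\rho(t')\Big)^{1/2}+\frac1\delta\Big|\int_{t'}^t\sqrt{2K}\Big| .
\end{equation}

\subsection{The sharp inequality and concentration}

Let $\rho_*=w_*^3$ be the centred Lane-Emden density with $U[\rho_*]=1$. It is radially decreasing, with support $\overline{B_{R_*}}$, and $4w_*=(c_*-\phi_{\rho_*})_+$ for some $c_*<0$. We use the sharp inequality \cite{LO,LY,BCL}
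\begin{equation}\label{sharp}
-W[\rho]\le(M/M_c)^{2/3}\,U[\rho]\qquad(0\le\rho\in L^1\cap L^{4/3}).
\end{equation}
Equality holds only for multiples of translates of dilates of $\rho_*$. The next lemma is standard; a proof is given in Appendix~\ref{App}.

\begin{lemma}\label{cc}
If $U[\rho_n]\le1$, $\limsup M[\rho_n]\le M_c$ and $\liminf(-W[\rho_n])\ge1$, then translates of $\rho_n$ converge to $\rho_*$ in $L^1\cap L^{4/3}$. Consequently, for each $\mu>0$ there are $\eta_0,A>0$ with the following property. If $M\le M_c+\eta_0$ and $V\le\eta_0U$, then the mass outside some ball of radius $A/U$ is at most $\mu$.
\end{lemma}

\begin{corollary}\label{rough}
For each $\Lambda\ge1$ there is $\eta>0$ such that every centred density with $M\le M_c+\eta$ and $\rad\le\Lambda R$ satisfies $VR\ge-1$.
\end{corollary}

\begin{proof}
Dilate so that $R=1$. If $V<-1$, then \eqref{sharp} gives $U\gtrsim1/\eta$. Let $X$ be the centre of the ball in Lemma~\ref{cc}. Then
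\[
1=I\le\int|x-X|^2\rho\le M(A/U)^2+\mu(2\Lambda+1)^2 .
\]
This is false if first $\mu$ and then $\eta$ are small.
\end{proof}

\section{Formulation and statement of the results}\label{S:form}

\subsection{Equation in self-similar coordinates}

Let $\lambda=\lambda_*(t)$, so that $\dot\lambda^2=2/\lambda$ and $\lambda^2\ddot\lambda=-1$. Put $s=(\log\lambda)/\sqrt2$, $y=x/\lambda$ and
\begin{equation}\label{ss}
\rho(t,x)=\lambda^{-3}\vr(s,y),\qquad u(t,x)=\lambda^{-1/2}\big(v(s,y)+\sqrt2\,y\big).
\end{equation}
Then $(\vr,v)$ solves the following system with $(q,a,\kappa)=(0,1,1/\sqrt2)$:
\begin{equation}\label{forced}
\begin{aligned}
\partial_s\vr+\dv(\vr v)&=0,\\
\partial_s(\vr v)+\dv(\vr v\otimes v)+\nabla\vr^{4/3}+\vr\nabla\phi_\vr&=\vr\,(q+ay)-\kappa\vr v .
\end{aligned}
\end{equation}
Other constants $q\in\R^3$ and $a,\kappa\ge0$ will arise from further rescaling.

When we work with $(\vr,v)$, the symbols $K,U,W,V,I$ refer to $(\vr,v)$, while $E$ remains the physical energy. Set $H=K+V-\frac12I$. Substituting \eqref{ss} in the energy, and testing \eqref{forced} with $y$, we find
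\begin{equation}\label{ssid}
\lambda E=H+\tfrac1{\sqrt2}I_s+\tfrac32I,\qquad I_{ss}+\tfrac1{\sqrt2}I_s=2K+2H+3I .
\end{equation}
If $E$ is monotone, we differentiate the first identity and use the second to obtain
\begin{equation}\label{lyap}
\mathrm dH=\lambda\dd E-\sqrt2\,K\dd s .
\end{equation}

\subsection{The main theorems}

The following statements hold for an absolute constant $\eta>0$.

\begin{theorem}[Rigidity of collapse]\label{T1}
Let $(\rho,u)$ be a star on $(t_0,T)$, $T<\infty$, with mass $M<M_c+\eta$. Suppose that $E$ is monotone and stays bounded as $t\uparrow T$. Suppose also that for some $x_0\in\R^3$,
\[
\int|x-x_0|^2\rho(t,x)\dd x\to0\qquad\text{as }t\uparrow T .
\]
\begin{enumerate}
\item[(i)] Then $M\ge M_c$.
\item[(ii)] If the star is conservative, or more generally if $E$ is non-decreasing, then it is a GW star \eqref{GW} on all of $(t_0,T)$. One has $(\bar\rho,a)=(\rho_*,0)$ if $M=M_c$, and $(\bar\rho,a)=(\rho_M,1)$ if $M>M_c$.
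\item[(iii)] If $M>M_c$, then for either direction of monotonicity of $E$ the following holds in the centred frame, with $\lambda=\lambda_*(T-t)$:
\[
\|\lambda^3\rho(t,\lambda\,\cdot)-\rho_M\|_{L^1\cap L^{4/3}}+\lambda\int\rho\Big|u+\frac{2x}{3(T-t)}\Big|^2\to0\qquad\text{as }t\uparrow T .
\]
\end{enumerate}
\end{theorem}

Thus a conservative star in this mass range cannot contract to a point if at some time it is not spherical, or has vorticity, or is not moving homologously. Read backwards in time, (ii) says that the GW stars are the only admissible stars of bounded energy that emerge from a point of mass less than $M_c+\eta$.

We say that a star on $(0,\infty)$ \emph{disperses} if $t^{-1}\int_1^t|W|\to0$ as $t\to\infty$.

\begin{theorem}[Universality of expansion]\label{T2}
Let $(\rho,u)$ be a centred admissible star on $(0,\infty)$ with $M_c<M<M_c+\eta$. If it disperses, then $E_\infty=\lim_{t\to\infty}E(t)\ge0$, and:
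\begin{enumerate}
\item[(i)] if $E_\infty>0$, then $E_\infty\le\liminf I/t^2\le\limsup I/t^2\le2E_\infty$;
\item[(ii)] if $E_\infty=0$, then $\rad(t)=O(t^{2/3})$ and, with $\lambda=\lambda_*(t)$,
\[
\|\lambda^3\rho(t,\lambda\,\cdot)-\rho_M\|_{L^1\cap L^{4/3}}+\lambda\int\rho\Big|u-\frac{2x}{3t}\Big|^2\to0\qquad\text{as }t\to\infty .
\]
\end{enumerate}
The conclusion of (ii) also holds without assuming dispersal, provided $E\ge0$ and either $I=o(t^2)$ or $\liminf\rad(t)/t=0$.
\end{theorem}

\begin{remark}
The constant $\eta$ comes from compactness and is not explicit. Theorem~\ref{T1} concerns collapse of the whole star, and does not classify the collapse of a part of it. Theorem~\ref{T2} classifies global solutions. Unlike \cite{HJL}, it does not construct them or give a rate of convergence.
\end{remark}

\subsection{Proof strategy}

After time reversal, collapse corresponds to $s\to-\infty$, while expansion corresponds to $s\to+\infty$. In both cases we first show that the support is bounded in the variable $y$. Weak solutions have no particle paths, so we use convex barriers and a De Giorgi iteration. Identity \eqref{lyap} then makes $K$ integrable in $s$.

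The main difficulty is to identify the limit, since the energy does not control $U$ when $M>M_c$. The density could oscillate, which would leave an excess pressure in the limit. Or a core of mass $M_c$ could shrink faster than $\lambda_*$, with the remaining mass spread over many intermediate scales. Compensated integrability excludes oscillations. It also shows that a light, slowly moving atmosphere has too little pressure to resist the pull of the core. The limit is therefore a solution of \eqref{profile} with the full mass, and we prove that $\rho_M$ is the only one.

Exact rigidity then follows from Sundman's function. It is monotone, and at the collapse time it attains the value of $VR$ at $\rho_M$. We show that this is the least value of $VR$ among densities whose support is not too large. So $G$ is constant, which forces homologous motion.

\section{Profiles and nonlinear coercivity}\label{S:prof}

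\subsection{Uniqueness of the profile}

For $a\ge0$, an \emph{$a$-profile} is a nonzero, nonnegative distributional solution $\rho\in L^1\cap L^{4/3}\cap L^{5/3}_{\rm loc}$ of \eqref{profile}, with compact support if $a>0$. No symmetry is assumed. Dilation by $\lambda$ replaces $a$ by $a\lambda^{-3}$, so $a/U^3$ is invariant. Testing a compactly supported solution of \eqref{profile} with constants and with $y$ gives
\begin{equation}\label{poho}
a\int y\rho=0,\qquad V=-aI .
\end{equation}

Let $\theta_\alpha$ be the radial solution of $\Delta\theta+\pi\theta^3=\frac34\alpha$ with $\theta(0)=1$. The Lane-Emden function $\theta_0$ has a simple first zero. Hence so does $\theta_\alpha$ for small $|\alpha|$. Cut off at that zero, $\theta_\alpha^3$ solves \eqref{profile} with $a=\alpha$. Its mass $\mathfrak M(\alpha)$, and its $U$ and $I$, are $C^1$ functions of $\alpha$.

\begin{lemma}\label{branch}
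Along this branch, $\mathfrak M$ and $\alpha/U^3$ are strictly increasing for small $|\alpha|$.
\end{lemma}

\begin{proof}
The second claim is clear. By \eqref{sharp} and \eqref{poho}, the function $(1+\alpha I/U)(M_c/\mathfrak M)^{2/3}$ has a maximum at $\alpha=0$. Hence $\mathfrak M'(0)=\frac32M_cI/U>0$.
\end{proof}

We also need solutions with a point mass.

\begin{lemma}\label{components}
Let $\nu=m\delta_X+\rho$ be a finite measure with $m\ge0$ and $\rho\ge0$. Put $O=\R^3\setminus\{X\}$ if $m>0$, and $O=\R^3$ otherwise. Suppose that $\rho\in L^{5/3}_{\rm loc}(O)$ and
\[
\nabla\rho^{4/3}+\rho\nabla\Psi=0\ \text{ in }O,\qquad \Psi=\phi_\nu-\tfrac a2|y|^2,\quad a\ge0 .
\]
Assume that either $\rho$ has compact support, or $a=m=0$ and $\rho\in L^{4/3}$. Then $w=\rho^{1/3}$ is continuous on $O$. Each component $\Omega$ of $\{w>0\}$ is bounded, and
\[
4w+\Psi=\mathrm{const}\ \text{ and }\ 4w\le-\phi_{\rho1_\Omega}\ \text{ on }\Omega,\qquad
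\int_\Omega\rho\ge\big(\tfrac23\big)^{3/2}M_c>0.54\,M_c .
\]
\end{lemma}

\begin{proof}
We have $\nabla\Psi\in L^{15/4}_{\rm loc}(O)$, so $p=\rho^{4/3}\in W^{1,1}_{\rm loc}(O)$. Apply the chain rule to $(p+\eps)^{1/4}$ and let $\eps\to0$. This gives $4\nabla w=-1_{\{w>0\}}\nabla\Psi$. Since $15/4>3$, $w$ is continuous, and $4w+\Psi$ equals a constant $c$ on $\Omega$.

Suppose $m>0$ and $X\in\overline\Omega$. Then $4w\ge c+m/|y-X|$ on $\Omega$. So $\Omega$ has no boundary points near $X$ other than $X$, and it contains a punctured ball. This contradicts $\rho\in L^1$.

In the case without compact support, $\nabla\phi_\rho\in L^{12/5}(\R^3)$, so $w\in L^{12}$ and $\rho\in L^4$. Hence $w$ is Lipschitz, and $w$ and $\phi_\rho$ tend to zero at infinity. If $\Omega$ is unbounded, then $c=0$. Thus $w>0$ on $\overline\Omega$, so $\Omega=\R^3$ and $\rho\gtrsim|y|^{-3}$ at infinity. This again contradicts $\rho\in L^1$.

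So $\Omega$ is bounded and $w=0$ on $\partial\Omega$. In $\Omega$ we have $\Delta(4w+\phi_{\rho1_\Omega})=3a\ge0$, and the maximum principle gives $4w\le-\phi_{\rho1_\Omega}$. Multiplying by $\rho$ and integrating, $\frac43U[\rho1_\Omega]\le-2W[\rho1_\Omega]$. Now use \eqref{sharp}.
\end{proof}

\begin{proposition}\label{unique}
Every $a$-profile with $M<M_c+\eta$ is a dilate of $\theta_\alpha^3$, up to a translation if $a=0$. Here $\alpha\ge0$ is the small root of $\mathfrak M(\alpha)=M$. In particular, such a $0$-profile has mass $M_c$, and each $M\in(M_c,M_c+\eta)$ carries exactly one $1$-profile $\rho_M$.
\end{proposition}

\begin{proof}
It suffices to consider $a_n$-profiles $\rho_n=w_n^3$ with $\limsup M[\rho_n]\le M_c$, and to prove the claim along a subsequence. By Lemma~\ref{components}, $\Omega_n=\{w_n>0\}$ is bounded and connected. We may assume that $\rho_n$ is centred and $U[\rho_n]=1$.

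\emph{Step 1: localisation.} Since $V[\rho_n]\le0$, Lemma~\ref{cc} gives $\rho_n(X_n+\cdot)\to\rho_*$ for some $X_n$. Then $a_nI[\rho_n]=-V[\rho_n]\to0$, so $a_n(1+|X_n|^2)\to0$. The bound $4w_n\le-\phi_{\rho_n}$ shows that $\rho_n$ is bounded in $L^4$. Hence the translated potentials converge in $C^1$.

On $\Omega_n$ we have
\[
w_n=f_n:=\tfrac14\big(c_n-\phi_{\rho_n}+\tfrac{a_n}2|y|^2\big).
\]
Evaluating at a point where the translates of $w_n$ converge to a positive limit gives $c_n\to c_*$. So $f_n(X_n+\cdot)\to f_*:=\frac14(c_*-\phi_{\rho_*})$ in $C^1_{\rm loc}$. The function $f_*$ is negative outside $\overline{B_{R_*}}$, and its radial derivative is negative away from the origin. Since $\Omega_n$ is connected, it lies in $X_n+B_{2R_*}$. Since $\rho_n$ is centred, $X_n\to0$. The set $\{f_n>0\}\cap B_{3R_*}$ is then star-shaped, hence connected, so it equals $\Omega_n$. Thus $\rho_n=(f_n)_+^3\,1_{B_{3R_*}}$.

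\emph{Step 2: symmetry.} Suppose that $\rho_n$ is not radial for infinitely many $n$. After rotations, it is not invariant under the reflection $\sigma$ in $\{y_1=0\}$. Put $g_n=f_n-f_n\circ\sigma\ne0$. Then $\rho_n-\rho_n\circ\sigma=b_ng_n$, where $b_n$ is supported in $B_{3R_*}$ and $b_n\to3w_*^2$ uniformly. Moreover
\[
g_n=\tfrac14|y|^{-1}*(b_ng_n),\qquad\int y_1b_ng_n=0 .
\]
After normalisation in $L^\infty$, a subsequence converges uniformly to an odd function $g\ne0$. It satisfies $\int y_1w_*^2g=0$, and on $\{y_1>0\}$,
\[
g=\mathcal Tg,\qquad \mathcal Tg(y):=\frac34\int_{z_1>0}\Big(\frac1{|y-z|}-\frac1{|y-\sigma z|}\Big)w_*^2(z)g(z)\dd z .
\]
The function $h=-\partial_1f_*$ is positive on $\{y_1>0\}$, and differentiating the equation for $f_*$ gives $h=\mathcal Th$. The operator $\mathcal T$ is symmetric with weight $w_*^2$. Integrating over the half-space,
\[
\int w_*^2h\,|\mathcal Tg|=\int w_*^2h\,|g|=\int w_*^2h\,\mathcal T|g| .
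\]
The kernel is positive, so $g$ has one sign on $\{y_1>0,\ w_*>0\}$. This contradicts $\int y_1w_*^2g=0$.

Hence $w_n$ is radial. It is therefore a rescaling of $\theta_\alpha$ with $\alpha=a_n/w_n(0)^3\to0$. Lemma~\ref{branch} finishes the proof.
\end{proof}

We write $\bar U=U[\rho_M]$ and $\bar I=I[\rho_M]$. By \eqref{poho}, $V[\rho_M]=-\bar I$.

\subsection{Coercivity}

The quantity $VR$ is invariant under dilations, and it equals $-\bar I^{3/2}$ at $\rho_M$. It is not bounded below, because a little mass can be moved very far away. A bound on the support removes this obstruction.

\begin{proposition}\label{coercive}
For each $\Lambda\ge1$ there is $\eta>0$ such that, for $M\in(M_c,M_c+\eta)$, every centred density of mass $M$ with $\rad\,U\le\Lambda\bar U$ satisfies $VR\ge-\bar I^{3/2}$.
\end{proposition}

\begin{proof}
Dilate $\rho$ so that $U[\rho]=1$. Let $\bar\rho$ be the dilate of $\rho_M$ with $U[\bar\rho]=1$. It is an $a$-profile with $a=\bar U^{-3}$, and $\rad[\rho]\le\Lambda a^{-1/3}$. As $M\downarrow M_c$ we have $a\to0$ and $\bar\rho\to\rho_*$. Put
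\[
k(r)=\frac1r+\frac{ar^2}{2M},\qquad Q[\rho]=\frac12\iint k(|y-z|)\rho(y)\rho(z).
\]
For centred densities of mass $M$, $Q=-W+\frac a2I$. It suffices to prove $Q[\rho]\le Q[\bar\rho]$. Indeed, by \eqref{poho} this reads $-V+\frac a2I\le\frac32aI[\bar\rho]$. If $V<0$, the arithmetic-geometric mean inequality then gives $V^2I\le a^2I[\bar\rho]^3=\bar I^3$.

\emph{Step 1: a decreasing kernel.} Let $d=ca^{-1/3}$, with $c=c(\Lambda)>0$ so small that $k$ decreases on $(0,d]$ and $k\le k(d)$ on $[d,2\Lambda a^{-1/3}]$. Define $\tilde k(r)=k(\min(r,d))-k(d)$, and let $\tilde Q$ be the corresponding functional. Then $\tilde k$ is non-increasing, $\tilde k\ge0$, and
\[
0\le1/r-\tilde k(r)\le C_\Lambda a^{1/3}.
\]
Also $Q[\rho]\le\tilde Q[\rho]+\frac12k(d)M^2$, and equality holds for $\bar\rho$ when $a$ is small. So it suffices to show that $\bar\rho$ maximises $\tilde Q$ on
\[
\mathcal C=\Big\{\rho\ge0:\ \int\rho\le M,\ U[\rho]\le1\Big\}.
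\]

By Riesz's rearrangement inequality there is a radially non-increasing maximising sequence. It is bounded by $CM|y|^{-3}$, so by Helly's theorem it has a subsequence converging in $L^{6/5}$. The functional $\tilde Q$ is continuous on $L^{6/5}$. Hence there is a radially non-increasing maximiser $\tilde\rho=\tilde w^3$.

\emph{Step 2: the maximiser is $\bar\rho$.} Consider any sequence $M\downarrow M_c$; we pass to subsequences freely. Since $-W[\tilde\rho]\ge\tilde Q[\bar\rho]\to1$, Lemma~\ref{cc} gives $\tilde\rho\to\rho_*$.

The density $\tilde\rho$ also maximises the linear functional $\int(\tilde k*\tilde\rho)\rho$ on the convex set $\mathcal C$. So there are multipliers $\beta,\gamma\ge0$, for the constraints on $U$ and on the mass respectively, with
\[
4\beta\tilde w=\tilde k*\tilde\rho-\gamma\qquad\text{on }\{\tilde w>0\}.
\]
Both $\tilde w$ and $\tilde k*\tilde\rho$ converge almost everywhere. Evaluating at two points where $w_*$ takes different positive values gives $\beta\to1$ and $\gamma\to-c_*>0$. Hence both constraints are active.

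It also follows that $\tilde w\lesssim-\phi_{\tilde\rho}$ is bounded in $L^{12}$. So $\tilde k*\tilde\rho\to-\phi_{\rho_*}$ uniformly, and $\tilde\rho$ is supported in $B_{2R_*}$. As $d\ge4R_*$, the truncation plays no role on this support, and there
\[
4\beta\tilde w+\phi_{\tilde\rho}-\tfrac a2|y|^2=\mathrm{const}.
\]
Thus $\beta^{-3/2}\tilde\rho$ is an $(a\beta^{-3/2})$-profile. Its mass is $\beta^{-3/2}M$, and its invariant $a/U^3$ has the value $\beta^{9/2}a$. For $\bar\rho$ the corresponding values are $M$ and $a$. By Proposition~\ref{unique} and Lemma~\ref{branch}, the mass and the invariant increase together. Therefore $\beta=1$ and $\tilde\rho=\bar\rho$.
\end{proof}

\section{Confinement of the support}\label{S:conf}

\begin{lemma}[Concave barriers]\label{barrier}
There is $L\ge1$ with the following property. Consider a star on $(t_0,t_1)$, $t_1\le\infty$, and a smooth function $\lambda>0$ with $\lambda^2\ddot\lambda\le-1$ and $R\le\lambda$. Suppose that $\int(|x|-L\lambda)_+\rho$ tends to zero at each finite endpoint, and is $o(t)$ at infinity if $t_1=\infty$. Then $\rad\le2L\lambda$ on $(t_0,t_1)$.
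\end{lemma}

\begin{proof}
Put $\vr(t,y)=\lambda^3\rho(t,\lambda y)$ and
\[
r_j=(2-2^{-j})L,\qquad\mu_j=\sup_t\int_{|y|>r_j}\vr .
\]
We prove $\mu_j\le64^{-j}L^{-2}$ by induction, which gives the lemma. The case $j=0$ follows from $R\le\lambda$. Assume the bound up to $j$.

Let $\psi$ vanish on $(-\infty,0]$ and satisfy $\psi''(d)=\min(d,2-d)_+$. Then $\psi$ is convex, $0\le\psi'\le1$, and $\psi(d)=d^3/6$ on $[0,1]$. Set
\[
r=\tfrac12(r_j+r_{j+1}),\qquad \chi(y)=\psi(|y|-r),\qquad\omega=\Delta\chi,\qquad F(t)=\lambda\int\chi\vr .
\]
The Hessian $\nabla^2\chi$ is Lipschitz and lies between $0$ and $\omega\,\mathrm{Id}$. Also $y\cdot\nabla\chi-\chi\ge L\psi'$, where $\psi'=\psi'(|y|-r)$.

We differentiate $F=\int\lambda\chi(x/\lambda)\rho\dd x$ twice, using \eqref{EP} and \eqref{sym}. The terms containing $u$ and $\dot\lambda$ combine into $\lambda^{-1}\int\rho\,\nabla^2\chi(u-\dot\lambda y,u-\dot\lambda y)\ge0$. The term containing $\ddot\lambda$ is $-\ddot\lambda\int(y\cdot\nabla\chi-\chi)\vr$. Hence
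\begin{equation}\label{Fdd}
\lambda^2\ddot F\ge L\int\psi'\vr+\int\omega\vr^{4/3}-\frac12\iint\Gamma\,\vr(y)\vr(z),\qquad
\Gamma=\frac{(\nabla\chi(y)-\nabla\chi(z))\cdot(y-z)}{|y-z|^3}.
\end{equation}

First consider pairs with $|y|,|z|>r_j$. For these, $\Gamma\le\min(\omega(y),\omega(z))/|y-z|+C$. By the layer cake formula and \eqref{sharp}, their contribution is at most
\[
\int_0^\infty\big|W[\vr1_{\{\omega>h\}}]\big|\dd h+C\mu_j^2\le3(\mu_j/M_c)^{2/3}\int\omega\vr^{4/3}+C\mu_j^2 .
\]
For large $L$ the pressure term in \eqref{Fdd} absorbs the first term on the right.

Next consider pairs with $|z|\le r_j<|y|$. For these, $\Gamma\le\psi'(|y|-r)|y-z|^{-2}$, which vanishes unless $|y|>r$. Since $r-r_i\ge2^{-i-2}L$ for $i\le j$, the induction hypothesis gives, for $|y|>r$,
\[
\int_{|z|\le r_j}\frac{\vr(z)\dd z}{|y-z|^2}\le\frac{16M}{L^2}+\sum_{i=1}^j\frac{4^{i+2}\mu_{i-1}}{L^2}\le\frac C{L^2}\le L .
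\]
So the first term in \eqref{Fdd} absorbs these pairs. All remaining pairs have $\Gamma=0$.

We have shown that $\ddot F\ge-C\mu_j^2\lambda^{-2}\ge C\mu_j^2\ddot\lambda$. Thus $F-C\mu_j^2\lambda$ is convex. Since $F\le\int(|x|-L\lambda)_+\rho$, the endpoint conditions give $F\le C\mu_j^2\lambda$. As $\chi\ge8^{-j-2}/6$ for $|y|>r_{j+1}$, we conclude that $\mu_{j+1}\le C8^j\mu_j^2$. This closes the induction when $L$ is large.
\end{proof}

\begin{proposition}\label{confine}
There is $L_1\ge1$ such that every centred star with $M<M_c+\eta$ satisfies
\[
\rad(t)\le L_1\big(\rad_0+\beta(t-t_0)+(t-t_0)^{2/3}\big)\qquad\text{on }(t_0,t_1),
\]
provided $\rad_0$ and $\beta$ are as follows.
\begin{itemize}
\item Either the star is defined at $t_0$ and $\rad_0=\rad(t_0)$, or $I\to0$ as $t\downarrow t_0$ and $\rad_0=0$.
\item Either the star is defined at $t_1$ and $\beta=\rad(t_1)/(t_1-t_0)$, or $t_1=\infty$, $I=o(t^2)$ and $\beta=0$.
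\end{itemize}
\end{proposition}

\begin{proof}
Take $t_0=0$, fix $\eps>0$, and put
\[
\lambda_A(t)=\big(1+\sqrt{2M_c}\,\big)\big(\rad_0+\eps+(\beta+\eps)t\big)+At^{2/3}.
\]
Then $\lambda_A^2\ddot\lambda_A\le-\frac29A^3$, and $R<\lambda_0$ near both endpoints. Let $A$ be the least number $A\ge3$ with $R\le\lambda_A$ on $(0,t_1)$. The endpoint conditions of Lemma~\ref{barrier} hold, so $\rad\le2L\lambda_A$.

Suppose $A>3$. Then $R-\lambda_A$ attains its maximum, zero, at an interior time. Near that time $R\ge\lambda_A/2$, so $\rad\le4LR$. Corollary~\ref{rough} and \eqref{sundman} give $\ddot R\ge-R^{-2}\ge-4\lambda_A^{-2}$. But $\ddot\lambda_A\le-6\lambda_A^{-2}$, so $R-\lambda_A$ is strictly convex there. This is a contradiction. Hence $A=3$, and we let $\eps\to0$.
\end{proof}

\section{Solutions with small kinetic energy}\label{S:slow}

In this section $(\vr,v)$ solves \eqref{forced} on a neighbourhood of $\{|s|\le2\}$, with the regularity of Definition~\ref{star}. We write $p=\vr^{4/3}$ and $\mathcal K=\int_{-2}^2K\dd s$. The space-time tensor
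\begin{equation}\label{tensor}
\mathsf A=\begin{pmatrix}\vr&\vr v^T\\ \vr v&\vr v\otimes v+p\,\mathrm{Id}\end{pmatrix}
\end{equation}
is positive semidefinite and satisfies
\[
\det\mathsf A=\vr^5,\qquad\Dv\mathsf A=\big(0,\ \vr(q+ay-\kappa v-\nabla\phi_\vr)\big).
\]

\subsection{A local bound on the pressure}

\begin{lemma}\label{local}
There is an absolute constant $\mu_0\in(0,M_c/2)$ with the following property. Let $D'\Subset D$ be bounded open sets, and suppose
\[
\mu:=\mathcal K+\sup_{|s|\le2}\int_D\vr\le\mu_0 .
\]
Then
\[
\int_{-1}^1\!\int_{D'}\vr^{5/3}\le C'\mu^{4/3},\qquad\int_{-1}^1\!\int_{D'}p\le C'\mu^{7/6},
\]
where $C'$ depends only on $D$, $D'$ and an upper bound for $|q|+a+\kappa$.
\end{lemma}

\begin{proof}
The second bound follows from the first, since $p=\vr^{1/2}\vr^{5/6}$. Fix $0<\delta_0<\min(1,\operatorname{dist}(D',\partial D))$. For $0\le\theta\le1$, let $D_\theta$ be the $\theta\delta_0$-neighbourhood of $D'$, and put
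\[
Z(\theta)=\int_{|s|<1+\theta}\int_{D_\theta}\vr^{5/3}<\infty .
\]
Fix $\theta<\theta'$ and set $\delta=\delta_0(\theta'-\theta)/2$. Let $\zeta(y)$ be a cutoff that equals one on $D_\theta$, is supported within distance $\delta$ of it, and has $|\nabla\zeta|\lesssim\delta^{-1}$. Choose time cutoffs $\tau_i(s)$ with bounded overlap and $|\tau_i'|\lesssim\delta^{-2}$, supported in subintervals of $\{|s|<1+\theta'\}$ of length $\lesssim\delta^2$. We require the sets $\{\tau_i=1\}$ to cover $\{|s|\le1+\theta\}$.

The time component of $\Dv(\tau_i\zeta\mathsf A)$ is $\tau_i'\zeta\vr+\tau_i\vr v\cdot\nabla\zeta$. Its $L^1$ norm is at most
\[
C\mu+C\delta^{-1}(\delta^2\mu\mathcal K)^{1/2}\le C\mu .
\]
Here $C$ is absolute, thanks to the short time intervals.

The $L^1$ norms of the space components, summed over $i$, are at most
\[
C\mu^{1/3}Z(\theta')+C\delta^{-1}\mu^{1/2}Z(\theta')^{1/2}+C'\delta^{-2}\mu .
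\]
The first term is the attraction of the mass within distance $\delta$, estimated by \eqref{HLS2}. The second is the pressure. The third accounts for all other terms, including the attraction of the more distant mass.

Now apply \eqref{serre2} to each $\tau_i\zeta\mathsf A$, sum over $i$, and use Young's inequality:
\[
Z(\theta)\le\big(C\mu^{2/3}+\tfrac14\big)Z(\theta')+C'(\theta'-\theta)^{-2}\mu^{4/3}.
\]
Choose $\mu_0$ with $C\mu_0^{2/3}\le\frac14$, and iterate along $\theta_k=1-(3/4)^k$.
\end{proof}

\subsection{Limits are static}

\begin{lemma}\label{static}
Let $(\vr_n,v_n)$ solve \eqref{forced} with coefficients converging to $(q,a,\kappa)$. Suppose that $\mathcal K_n\to0$ and $\vr_n(0)\to\nu$ vaguely. Let $O=\{y:\nu(\{y\})<\mu_0\}$. Then on $O$ the measure $\nu$ has a density $\rho\in L^{5/3}_{\rm loc}(O)$, and
\[
\nabla\rho^{4/3}+\rho\nabla\phi_\nu=\rho\,(q+ay)\qquad\text{in }O .
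\]
\end{lemma}

\begin{proof}
The set $O$ is open, since its complement is finite. By the continuity equation, $\vr_n(s)\to\nu$ vaguely for every $s$. By \eqref{transport}, Lemma~\ref{local} applies to a small ball around any point of $O$ when $n$ is large. So locally in $(-1,1)\times O$, along a subsequence, $\vr_n\rightharpoonup\rho$ in $L^{5/3}$ and $p_n\rightharpoonup P$ in $L^{5/4}$. Convexity gives $P\ge\rho^{4/3}$. Moreover $\mathsf A_n\rightharpoonup\operatorname{diag}(\rho,P,P,P)$ in $L^1_{\rm loc}$, and $\Dv\mathsf A_n$ is bounded in $L^1_{\rm loc}$ by \eqref{HLS2}.

We pass to the limit in the gravity term through \eqref{sym}, with a test field compactly supported in $(-1,1)\times O$. By \eqref{HLS2}, pairs at distance less than $\eps$ contribute $O(\eps)$ uniformly in $n$. Away from the diagonal the kernel is continuous and vanishes at infinity. Hence $\nabla P+\rho\nabla\phi_\nu=\rho(q+ay)$. It remains to prove $P\le\rho^{4/3}$.

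Fix a space-time ball $\mathcal B\Subset(-1,1)\times O$, numbers $\eps,h>0$, and the matrix $S=\operatorname{diag}(h^3,h^{-1},h^{-1},h^{-1})$, which has determinant one. The functions
\[
g_n=\frac{\eps+p_n}{\eps+P}
\]
converge weakly to $1$ in $L^1(\mathcal B)$. Let $\Theta_n$ be the Brenier potential that transports the normalised measure $g_n1_{\mathcal B}$ to the uniform probability measure on $S\mathcal B$ (see Appendix~\ref{App}). Then $\det\nabla^2\Theta_n=(1+o(1))g_n$ on $\mathcal B$.

By compactness and the uniqueness of Brenier maps, $\Theta_n$ converges on $\mathcal B$, up to constants, to $\Theta(\xi)=\frac12\xi\cdot S\xi$. The functions $\Theta_n$ are convex and $\Theta$ is smooth, so $\nabla\Theta_n\to\nabla\Theta$ in $L^\infty_{\rm loc}(\mathcal B)$. For $0\le\zeta\in C_c^\infty(\mathcal B)$, inequality \eqref{serre1} now gives
\[
(4+o(1))\int\zeta\vr_n^{5/4}g_n^{1/4}\le-\int\nabla\Theta_n\cdot\Dv(\zeta\mathsf A_n)=\int\zeta\,\mathsf A_n:S+o(1).
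\]
The integrand on the left is at least $\zeta p_n^{19/16}(\eps+P)^{-1/4}$, which is convex in $p_n$. Let $n\to\infty$ and then $\eps\to0$. Since $\zeta$ is arbitrary,
\[
4P^{15/16}\le h^3\rho+3h^{-1}P\qquad\text{almost everywhere.}
\]
Taking the infimum over rational $h$ gives $P^{15/16}\le\rho^{1/4}P^{3/4}$, that is, $P\le\rho^{4/3}$.
\end{proof}

\subsection{A light atmosphere cannot hover}

\begin{lemma}\label{hover}
There are absolute constants $\mu_1\in(0,\mu_0)$ and $\eps_1>0$ with the following property. Suppose that $M\ge M_c$, $|q|+a\le\eps_1$, $\kappa\le1$, $\mathcal K\le\mu_1$ and $\int_{|y|\ge1/16}\vr(0)\le\mu_1$. Then
\[
\int_{1\le|y|<2}\vr(0)\le\frac1{14}\int_{1/8\le|y|<16}\vr(0)+C\mathcal K .
\]
\end{lemma}

\begin{proof}
Call the two integrals $m$ and $m^*$. Take $D=\{\frac14<|y|<8\}$ and $D'=\{\frac13<|y|<6\}$, and let $\mu$ be as in Lemma~\ref{local}. By \eqref{transport},
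\[
\mu\le2m^*+C\mathcal K\le C\mu_1,
\]
and the mass outside $B_{1/8}$ is at most $C\mu_1$ for $|s|\le2$. So Lemma~\ref{local} applies if $\mu_1$ is small.

Let $\zeta(y)$ be a cutoff that equals one on $\{\frac34\le|y|\le3\}$ and is supported in $\{\frac12\le|y|\le4\}$. Let $\tau(s)$ be a cutoff that equals one for $|s|\le\frac12$ and is supported in $(-1,1)$. We test the momentum equation with $\tau\zeta y$ and split the gravitational force into three parts.
\begin{itemize}
\item The mass in $B_{1/8}$ is at least $M_c/2$. On the support of $\zeta$ its contribution to $y\cdot\nabla\phi_\vr$ is at least some $c>0$.
\item The mass in $D'$ contributes $O(\mu^{5/3})$ to the tested equation, by \eqref{HLS2} and Lemma~\ref{local}.
\item The remaining mass is at distance at least $\frac16$ from the support of $\zeta$, and contributes $O(\mu_1\mu)$.
\end{itemize}
The pressure contributes $O(\mu^{7/6})$. The external force contributes $O(\eps_1\mu)$. The terms containing $v$ contribute $O(\mathcal K+(\mu\mathcal K)^{1/2})$. Hence
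\[
\iint\tau\zeta\vr\le C\big(\mu_1^{1/6}+\eps_1\big)\mu+C(\mu\mathcal K)^{1/2}+C\mathcal K .
\]
By \eqref{transport} again, $m\le2\iint\tau\zeta\vr+C\mathcal K$. Now use Young's inequality and $\mu\le2m^*+C\mathcal K$, and choose $\mu_1$ and $\eps_1$ small.
\end{proof}

\section{Convergence and proof of the main theorems}\label{S:proof}

\subsection{Convergence to the Goldreich-Weber profile}

Set $L_2=2L_1$.

\begin{proposition}\label{converge}
Consider a centred star with $M_c<M<M_c+\eta$, in one of the following situations.
\begin{enumerate}
\item[(a)] It is defined for small $t>0$, $I\to0$ as $t\downarrow0$, and $E$ is monotone and bounded near $0$.
\item[(b)] It is defined and admissible for large $t$, with $E\ge0$ and $\rad(t)\le L_2t^{2/3}$.
\end{enumerate}
Use the coordinates \eqref{ss}, and let $s\to-\infty$ in case (a) and $s\to+\infty$ in case (b). Then eventually $\rad[\vr(s)]\le L_2$, and
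\[
\vr(s)\to\rho_M\ \text{ in }L^1\cap L^{4/3},\qquad K\to0,\qquad I_s\to0 .
\]
\end{proposition}

\begin{proof}
In case (a), Proposition~\ref{confine} gives $\rad(t)\le L_2t^{2/3}$ for small $t$. So in both cases $\vr$ is supported in $\overline{B_{L_2}}$ on a half-line of times $s$, to which we restrict. In particular $I$ is bounded.

\emph{Step 1: the Lyapunov function.} In case (a), \eqref{lyap} shows that $H-\int_{-\infty}^s\lambda\dd E$ is monotone. By \eqref{ssid}, its averages over unit intervals are bounded. In case (b), $H$ is non-increasing, and its averages are bounded below because $E\ge0$. In both cases it follows that $H$ has a finite limit $H_\infty$, and that $K$ is integrable on the half-line. Also $V\le H+\frac12I$ is bounded above.

Since $I_s^2\le8IK$, we have $I_s\in L^2$. By \eqref{ssid}, $I_{ss}\in L^1+L^\infty$. Hence $I_s\to0$. Integrating the second identity in \eqref{ssid} over unit intervals gives
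\begin{equation}\label{Hinf}
I\to-\tfrac23H_\infty .
\end{equation}

\emph{Step 2: good times and the scale of the core.} Let $s_n'$ be any sequence tending to the infinite end of the half-line. By the weak $(1,1)$ maximal inequality, there are $s_n$ with $|s_n-s_n'|\le1$, and $k_n\to0$, such that
\[
\int_{|s-s_n|<h}K\dd s\le k_nh\qquad\text{for all }0<h\le2L_2^{3/2}.
\]
Let $\ell_n\in(0,L_2]$ be the least radius of a closed ball outside which $\vr(s_n)$ has mass at most $\mu_1$. Let $X_n$ be the centre of such a ball. Along a subsequence, $\ell_n\to\ell$ and $X_n\to X$.

For $0<r\le L_2$ define
\[
\vr_n^r(s,y)=r^3\vr(s_n+r^{3/2}s,X_n+ry),\qquad v_n^r(s,y)=r^{1/2}v(s_n+r^{3/2}s,X_n+ry).
\]
This pair solves \eqref{forced} with
\begin{equation}\label{rescaled}
(q,a,\kappa)=\big(r^2X_n,\ r^3,\ r^{3/2}/\sqrt2\,\big),\qquad\mathcal K\le2k_nr .
\end{equation}

We claim that $U[\vr_n^{\ell_n}(s)]$ is bounded for $|s|\le2$ and large $n$. Suppose not. Since $V$ is bounded above, Lemma~\ref{cc} with $\mu=\mu_1/2$ applies along a subsequence. It shows that at some time all but $\mu_1/2$ of the mass lies in a ball whose radius tends to zero. By \eqref{transport}, at time $0$ all but $\mu_1$ of the mass then lies in a ball of radius $\frac12$. This contradicts the minimality of $\ell_n$.

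So a subsequence of $\vr_n^{\ell_n}(0)$ converges vaguely to a density $\rho^\infty\in L^1\cap L^{4/3}$, of mass between $M-\mu_1$ and $M$. Lemma~\ref{static} applies to it with $O=\R^3$.

\emph{Step 3: $\ell>0$.} Suppose $\ell=0$. Then $\rho^\infty$ is a $0$-profile, so it has mass $M_c<M$ by Proposition~\ref{unique}. We reach a contradiction by showing that no mass is lost in the limit.

First take $r=1$. A subsequential limit of $\vr(s_n)$ has an atom of mass at least $M-\mu_1$ at $X$. By Lemmas~\ref{static} and~\ref{components}, the rest of this limit is either zero or has mass greater than $M_c/2>\mu_1$. So it is zero, and $\vr(s_n)\to M\delta_X$.

Now we treat the intermediate scales. Let $m_{n,j}$ be the mass of $\vr(s_n)$ in the shell $\{2^j\ell_n\le|y-X_n|<2^{j+1}\ell_n\}$. Fix $r_1\in(0,1]$ so small that $r_1^2|X_n|+r_1^3\le\eps_1$ for all $n$. Let $n$ be large, $j\ge5$, and $r=2^j\ell_n\le r_1$. By \eqref{rescaled}, Lemma~\ref{hover} applies to $\vr_n^r$ and gives
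\[
m_{n,j}\le\frac1{14}\sum_{|i-j|\le3}m_{n,i}+Ck_n2^j\ell_n .
\]
Summing over $j\ge J\ge5$,
\[
\sum_{j\ge J}m_{n,j}\le\frac12\sum_{j\ge J-3}m_{n,j}+Ck_n+\int_{|y-X_n|\ge r_1}\vr(s_n).
\]
The last two terms tend to zero. So $T_J=\limsup_n\sum_{j\ge J}m_{n,j}$ satisfies $T_J\le\frac12T_{J-3}$, and $T_J\to0$ as $J\to\infty$. Thus the sequence $\vr_n^{\ell_n}(0)$ is tight and $\rho^\infty$ has mass $M$. This is the desired contradiction.

\emph{Step 4: conclusion.} Since $\ell>0$, we can undo the rescaling. The supports are bounded, so $\vr(s_n)$ converges weakly to a $1$-profile of mass $M$. This is $\rho_M$ by Proposition~\ref{unique}. As $K$ is integrable, $\vr(s_n')$ has the same limit. The sequence $s_n'$ was arbitrary, so $\vr(s)\rightharpoonup\rho_M$ as measures.

By Lemma~\ref{cc}, $U$ is then eventually bounded. Hence $W\to W[\rho_M]$, and also $I\to\bar I$. By \eqref{Hinf},
\[
H_\infty=-\tfrac32\bar I=\bar U+W[\rho_M]-\tfrac12\bar I ,
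\]
so $K+U\to\bar U$. Weak lower semicontinuity gives $K\to0$ and $U\to\bar U$. Weak convergence together with convergence of the norms gives strong convergence in $L^{4/3}$. Since the supports are bounded, it gives convergence in $L^1$ as well.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}

We pass to the centred frame and reverse time. The star is then defined on an interval $(0,T')$, and $I\to0$ as $t\downarrow0$.

If $M<M_c$, then \eqref{sharp} bounds $U$ in terms of $E$. This is incompatible with $I\to0$, which proves (i). Part (iii) is Proposition~\ref{converge}(a).

In part (ii) the reversed star is admissible. We use the following observation. If $K_\sharp=0$ on an interval, then $u=(\dot R/R)x$ on $\{\rho>0\}$. The continuity equation then shows that $R^3\rho(t,R\,\cdot)$ does not depend on $t$.

\emph{The case $M=M_c$.} Here $V\ge0$, so $G\ge0$, and $R$ is convex by \eqref{sundman}. Since $R(0+)=0$, we have $\dot R>0$, so $G$ is non-increasing. But $G\le ER\to0$ as $t\downarrow0$. Hence $G=0$, which means $K_\sharp=V=0$. The density is therefore a dilate of $\rho_*$, by the equality case of \eqref{sharp}, and $\ddot R=0$.

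\emph{The case $M>M_c$, for small times.} Fix $\Lambda=4L_1L_2$ in Proposition~\ref{coercive}. The product $\rad\,U$ is invariant under dilations. So Proposition~\ref{converge} gives $\rad\,U\le2L_2\bar U$ for small $t$, and Proposition~\ref{coercive} yields
\begin{equation}\label{Y}
Y:=G+\bar I^{3/2}\ge K_\sharp R\ge0 .
\end{equation}
Proposition~\ref{converge} also gives $R/\lambda_*\to\bar I^{1/2}$ and $\lambda_*^{1/2}\dot R\to(2\bar I)^{1/2}$ as $t\downarrow0$. Since $ER\to0$, it follows that $Y\to0$. It also follows that $\dot R>0$ for small $t$, so $Y$ is non-increasing there by \eqref{sundman}. Hence $Y=0$ and $K_\sharp=0$ for small $t$.

By the observation above, $\rho(t)$ is a dilate of a fixed density. Letting $t\downarrow0$ identifies this density as $\rho_M$, with dilation factor $\lambda=R/\bar I^{1/2}$. Then \eqref{sundman} reads $\lambda^2\ddot\lambda=-1$. So the star is a GW star for small $t$.

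\emph{Continuation.} Let $(0,t_*)$ be the maximal interval on which this holds, and suppose $t_*<T'$. By weak continuity, $\rho(t_*)$ is a dilate of $\rho_M$. Hence $\rad(t_*)U(t_*)\le L_2\bar U$.

For $t$ slightly larger than $t_*$, Proposition~\ref{confine} gives $\rad(t)\le2L_1\rad(t_*)$. Moreover $\dot R$ and $W$ are continuous and $E$ is non-increasing, so
\[
U(t)\le E(t)-\tfrac12\dot R(t)^2-W(t)\le U(t_*)+o(1)\qquad\text{as }t\downarrow t_* .
\]
Thus $\rad\,U\le\Lambda\bar U$, and \eqref{Y} remains valid a little beyond $t_*$. By \eqref{sundman} and \eqref{Y},
\[
\mathrm dY\le\frac{|\dot R|}{R}\,Y\dd t,\qquad Y(t_*+)\le0 .
\]
Gronwall's inequality gives $Y=0$, and hence $K_\sharp=0$, a little beyond $t_*$. This contradicts the maximality of $t_*$. \qed

\subsection{Proof of Theorem~\ref{T2}}

Since $E\ge W$, dispersal gives $E_\infty\ge0$. The virial identity reads $\ddot I=2(E+K)$, and $0\le K\le E-W$. Therefore
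\[
2E\le\ddot I\le4E+2|W| .
\]
Integrating twice proves (i). It also shows that $I=o(t^2)$ when $E_\infty=0$.

Suppose now that $E\ge0$. If $I=o(t^2)$, apply Proposition~\ref{confine} on $(1,\infty)$. If instead $\liminf\rad(t)/t=0$, apply it on $(1,t_1)$ and let $t_1\to\infty$ along a sequence with $\rad(t_1)/t_1\to0$. In either case
\[
\rad(t)\le L_1\big(\rad(1)+t^{2/3}\big)\le L_2t^{2/3}\qquad\text{for large }t .
\]
Proposition~\ref{converge}(b) now gives (ii) and the last assertion of the theorem. \qed

\appendix
\section{Appendix}\label{App}

\subsection{Compensated integrability}

We use the theorem of Brenier \cite{Brenier} and McCann \cite{McCann} in the following form. Let $g\ge0$ be integrable with compact support in $\R^4$, and let $\Sigma$ be a bounded convex set of volume $\int g>0$. Then there is a convex function $\Theta$, with $\nabla\Theta\in\overline\Sigma$, whose gradient transports $g$ to Lebesgue measure on $\Sigma$. The gradient is unique almost everywhere on $\{g>0\}$. There the Alexandrov Hessian satisfies $\det\nabla^2\Theta=g$ almost everywhere.

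The next lemma and its proof are due to Serre \cite{Serre1,Serre2}. We include the proof because we need the intermediate inequality \eqref{serre1}.

\begin{lemma}\label{Serre}
Let $\mathsf B$ be a compactly supported field of symmetric positive semidefinite matrices on $\R\times\R^3$. Suppose that $\mathsf B$ and $\Dv\mathsf B=(d_0,d')$ are integrable. Then for every convex Lipschitz function $\Theta$,
\begin{equation}\label{serre1}
4\int(\det\mathsf B\,\det\nabla^2\Theta)^{1/4}\le-\int\nabla\Theta\cdot\Dv\mathsf B .
\end{equation}
Moreover
\begin{equation}\label{serre2}
\int(\det\mathsf B)^{1/3}\le C\|d_0\|_1^{1/3}\|d'\|_1 .
\end{equation}
In particular, every star satisfies $\rho\in L^{5/3}_{\rm loc}$.
\end{lemma}

\begin{proof}
For smooth $\Theta$, integrate the pointwise inequality $4(\det\mathsf B\det\nabla^2\Theta)^{1/4}\le\mathsf B:\nabla^2\Theta$ by parts. For general $\Theta$, mollify. The gradients and Hessians converge almost everywhere, so Fatou's lemma and dominated convergence give \eqref{serre1}.

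Let $g=\min((\det\mathsf B)^{1/3},N)$, which we may assume is not zero. Transport $16hg/\int g$ to the box $[-h,h]\times[-1,1]^3$. Then \eqref{serre1} gives
\[
h^{1/4}\Big(\int g\Big)^{3/4}\lesssim h\|d_0\|_1+\|d'\|_1 .
\]
Optimising in $h$ and letting $N\to\infty$ proves \eqref{serre2}. For the last claim, apply \eqref{serre2} to a cutoff of the tensor \eqref{tensor} formed from $(\rho,u)$.
\end{proof}

\subsection{Proof of Lemma~\ref{cc}}

This is the concentration-compactness argument of Lions \cite{Lions}; see \cite{CLLS} for a quantitative form of \eqref{sharp}. In $W[\rho_n]$, pairs at distance less than $\eps$ contribute $O(\eps^{1/2})$, by Young's inequality. Pairs at distance more than $1/\eps$ contribute $O(\eps)$. So some unit ball carries a mass bounded below. After translations, a subsequence converges weakly in $L^{4/3}$ to a density $\rho$ of mass $m\in(0,M_c]$.

Choose $r_n\to\infty$ so slowly that the masses of $\rho_n$ in $B_{r_n}$ and in $B_{2r_n}$ both tend to $m$. The part of $\rho_n$ between these two balls tends to zero in $L^{6/5}$. The inner and outer parts have vanishing interaction. Applying \eqref{sharp} to each of them gives
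\[
1\le\max\big\{(m/M_c)^{2/3},\ (1-m/M_c)^{2/3}\big\},
\]
so $m=M_c$.

The sequence is therefore tight, and $W[\rho_n]\to W[\rho]$. Hence $\rho$ is an optimiser of \eqref{sharp} with $U[\rho]=1$ and mass $M_c$, that is, a translate of $\rho_*$. The $L^{4/3}$ norms converge, so the convergence is strong in $L^{4/3}$, and by tightness also in $L^1$. The second assertion of the lemma follows by contradiction, after dilating so that $U=1$. \qed

\end{document}
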